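# Analyticity of the surface tension for uniformly convex gradient models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ∇φ interface model in dimension $d\ge2$, with a uniformly convex potential whose Hessian is bounded and Hölder continuous. We prove that its free energy and local correlations are real analytic in the temperature. If the potential is analytic in a strip, they are also real analytic in the tilt. The potential need not be close to a quadratic one. Both results follow from a zero-free region for the partition function that does not shrink with the volume. The proof adapts the massive cut-off and the high and low pass decomposition that Josien–Otto and Wang–Xu used for annealed Calderón–Zygmund estimates. These bring the model close to a Gaussian one at a large scale, from which a complex renormalization argument takes over.

## 1. Introduction

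### 1.1. Motivation and main results

Gradient models describe random interfaces and anharmonic crystals. Their macroscopic behavior is governed by the surface tension, which determines the limit shape, the hydrodynamic equation and the covariance of the fluctuations (see e.g. [FS, NS, Sh, AW]). We ask whether this function is real analytic.

There are three reasons for the question. First, analyticity is the classical criterion for the absence of a phase transition, and an essential singularity can hide behind derivatives that exist to all orders [I]. Second, analyticity is what makes cumulant expansions converge. Third, the model is massless: gradient correlations decay only like $|x|^{-d}$, so the theory of complete analyticity [DS] does not apply.

Precisely, let $d\ge2$ and $\mathbb T=(\mathbb Z/n\mathbb Z)^d$. Let $V\in C^2(\mathbb R^d)$ be *uniformly convex with Hölder continuous Hessian*: for some $\lambda,\gamma\in(0,1)$ and $\lambda_1<\infty$,
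$$\lambda I\le D^2V(v)\le\lambda^{-1}I,\qquad |D^2V(v)-D^2V(v')|\le\lambda_1|v-v'|^\gamma. \tag{1.1}$$
For $\phi:\mathbb T\to\mathbb R$ with $\phi(0)=0$, let $\nabla\phi(x)\in\mathbb R^d$ be the vector of forward differences. The *surface tension* at inverse temperature $\beta$ and tilt $u$ is
$$\sigma(\beta,u):=-\lim_{n\to\infty}n^{-d}\log\int\exp\Big(-\beta\sum_{x\in\mathbb T}V(u+\nabla\phi(x))\Big)\prod_{x\ne0}d\phi(x). \tag{1.2}$$
The limit exists by Lemma 6.2. We write $\langle\cdot\rangle_{n,\beta,u}$ for the associated Gibbs measure. We call $V$ *analytic in a strip* if, for some $c>0$,
$$V\text{ extends holomorphically to }\{|\operatorname{Im}v|<c\},\ \text{ with }\ |V(v)|\le C(1+|v|^2). \tag{1.3}$$

**Theorem 1.1 (analyticity).** *Suppose that $V$ satisfies (1.1). Then $\beta\mapsto\sigma(\beta,u)$ is real analytic on $(0,\infty)$ for every $u\in\mathbb R^d$. If $V$ also satisfies (1.3), then $\sigma$ is real analytic on $(0,\infty)\times\mathbb R^d$.*

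The underlying result concerns complex perturbations, for which we need a definition.

**Definition 1.2 (local functions).** A local function of range $\rho$ is a measurable map $F:(\mathbb R^d)^{\{y\in\mathbb Z^d:|y|\le\rho\}}\to\mathbb C$ with $\|F\|_*:=\sup|F(\eta)|/(1+|\eta|^2)<\infty$. For $\eta:\mathbb T\to\mathbb R^d$ we put $F_x(\eta):=F((\eta(x+y))_{|y|\le\rho})$.

**Theorem 1.3 (absence of zeros).** *Suppose that $V$ satisfies (1.1), and let $\rho\ge0$. There exist $\varepsilon>0$ and integers $n_0,L\ge2$, depending only on $d,\lambda,\lambda_1,\gamma,\rho$, such that*
$$\Big\langle\exp\Big(-\sum_{x\in\mathbb T}F_x(\nabla\phi)\Big)\Big\rangle_{n,1,0}\ne0 \tag{1.4}$$
*for all $n=n_0L^N$, $N\ge1$, and all local functions $F$ of range $\rho$ with $\|F\|_*\le\varepsilon$.*

**Corollary 1.4 (correlations).** *Assume (1.1), and let $f$ be a real $C^2$ local function with bounded Hessian. Define $\sigma(\beta,u,z)$ by adding $-z\sum_xf_x(\nabla\phi)$ to the exponent in (1.2). Near $z=0$, this function is real analytic in $(\beta,z)$, and in $(\beta,u,z)$ if (1.3) holds. The limit $\lim_{n\to\infty}\langle f_0(\nabla\phi)\rangle_{n,\beta,u}$ exists and equals $\partial_z\sigma(\beta,u,0)$, so it has the same analyticity.*

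**Remark 1.5 (earlier work).** Funaki and Spohn [FS] showed that $\sigma$ is $C^{1,1}$ in the tilt. For even nearest-neighbor potentials satisfying (1.1), Armstrong and Wu [AW] proved that $\sigma\in C^{2,\alpha}$, and they recorded the conjecture that $\sigma$ is smooth (see also [Sh, §10.1.1]). Armstrong and Dario [AD] obtained $\sigma\in C^2$ for $C^{1,1}$ potentials. Hydrodynamic and scaling limits for degenerate or non-convex potentials are studied in [D, BCS].

To our knowledge, analyticity was known only for small perturbations of a Gaussian measure, through the work of Gawędzki and Kupiainen [GK] and of Brydges and Yau [BY]. The differentiability results of [AKM, ABKM] are perturbative as well. The standard example is the lattice dipole gas, $V(v)=\sum_i(v_i^2/2+a\cos v_i)$, whose pressure was known to be analytic for small $|a|$. Corollary 1.4 gives the whole convex range $|a|<1$. Theorem 1.1 also covers $V(v)=\sum_i(v_i^2+a\log\cosh v_i)$ for every $a\ge0$.

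**Remark 1.6 (origin of the method).** We take the following scheme from Wang and Xu [WX], who build on Josien and Otto [JO].

- (i) Add a mass, and accept crude bounds that deteriorate as the mass vanishes.
- (ii) Split into a high and a low pass at an intermediate scale, where averaging gains more than the crude bounds lose.
- (iii) Decompose the probability space, and pay for bad bounds with small probabilities. This is the "total probability rule" of [WX].

We use the scheme only; no annealed Calderón–Zygmund theorem is invoked.

Several other ideas are borrowed. Neumann series for gradient models appear in [CS], and preconditioned Langevin dynamics in [HSV]. The resampling in Subsection 3.2 is in the spirit of Olivieri and Picco [OP]. Finite range decompositions come from [BGM], and the use of lower bounds on their symbols from [Bu]. The renormalization step follows the pattern of [BY, Br], with the reblocking of [AKM, ABKM] and weights modeled on [ABKM]. We prove the versions that we need.

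**Remark 1.7 (scope).** The perturbation in Theorem 1.3 may be non-convex or discontinuous. Potentials with unbounded Hessian are not covered. We do not know whether analyticity in the tilt holds without (1.3).

### 1.2. Organization of the paper

Section 2 introduces a mass at a large scale $\ell$ and the effective potential $U$ obtained by integrating out the massive field. Section 3 shows that $U$ is nearly affine on small, slowly varying fields, and that it is nearly of finite range. Section 4 decomposes the remaining Gaussian field and constructs weights for large fields. Section 5 carries out the renormalization and proves the main results. Section 6 is an appendix containing the quoted tools and the existence of the limit (1.2).

### 1.3. Notations

1. *Normalization.* After rescaling $\phi$ and renaming $\lambda$, we assume $\lambda I\le D^2V\le I$. We put $\theta:=1-\lambda$.

2. *Estimates.* The constants $c,C$ and those in $\lesssim,\sim$ depend only on $d,\lambda,\lambda_1,\gamma,\rho$. Constants $c_L,C_L$ may also depend on $L$. None depends on $\ell$, $k$ or $N$. The integer $\ell$ is always assumed large and is fixed last.

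3. *Parameters.* We set
$$M:=\lceil\log^2\ell\rceil,\quad R:=M\ell,\quad\omega:=e^{-\sqrt{\log\ell}},\quad s_i:=(i+1)d+3\ \ (i=0,1,2).$$
With $j_0:=3\cdot4^d+2$, let $R_k:=16j_0RL^k$ and $n:=4R_N$.

4. *Functions.* The product $f\cdot g$ is bilinear and, for fields, includes the sum over $\mathbb T$. We write $\|f\|_S$ for the $\ell^2(S)$ norm, $\|f\|:=\|f\|_{\mathbb T}$ and $[t]:=1+|t|$. For a symmetric matrix $a$, put $a[v]:=v\cdot av$ and $\mathcal L_a:=\nabla^*a\nabla$. We fix a smooth even $\chi:\mathbb R^d\to[0,1]$, supported in the unit ball and equal to $1$ near $0$.

5. *Symbols.* Convolution operators on $\mathbb Z^d$ are identified with their symbols and act on $\mathbb T$ by periodization. Here $|\xi|$ is the distance from $\xi$ to $2\pi\mathbb Z^d$.

6. *Geometry.* Distances on $\mathbb T$ are taken in the maximum norm. We tile $\mathbb T$ by *cells* of side $R$ and by nested *$k$-blocks* of side $R_k$. The torus itself is the only $(N+1)$-block. For a set $Y$ of cells or blocks, $|Y|$ is their number. For a set $Y$ of cells, $Y^{(j)}$ is $Y$ with $j$ layers of cells added.

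## 2. Preliminaries

We say that a symbol $m$ has *order $-j$ at scale $r\ge2$* if $|\partial^\alpha m(\xi)|\le C_\alpha(r^{-1}+|\xi|)^{-j-|\alpha|}$ for all $\alpha$. We denote by $\mathcal J_tm$ the operator obtained by multiplying the kernel of $m$ by $\chi(\cdot/t)$.

**Lemma 2.1 (multipliers).** *If $m$ has order $0$ at scale $r$, its kernel satisfies*
$$\sum_x|m(x)|\lesssim\log r,\qquad\sum_x|x||m(x)|\lesssim r. \tag{2.1}$$
*If $m$ has order $-2$ at scale $r$ and $t\ge r$, then for all $\alpha$ and $i\ge1$,*
$$|\partial^\alpha(m-\mathcal J_tm)(\xi)|\lesssim_{\alpha,i}\frac rt\,r^{2+|\alpha|}[r\xi]^{-i}. \tag{2.2}$$

*Proof.* A dyadic partition in $\xi$ writes a symbol of order $0$ as a sum over $1\le2^j\le2r$ of pieces with kernels $O(2^{-jd}[2^{-j}x]^{-d-2})$. This gives (2.1).

Next, $\mathcal J_tm(\xi)=\int m(\xi-y)t^d\check\chi(ty)\,dy$, where $\check\chi$ is a Schwartz function with integral $1$ and vanishing higher moments. For $|y'|\le|y|$ we have $|\nabla^i\partial^\alpha m(\xi-y')|\lesssim r^{2+|\alpha|+i}[r\xi]^{-i}[ry]^i$. Taylor's formula now gives (2.2). ∎

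Let $m_{r,s}:=r^{-2}(1+r^2\mathcal L_I)^{2-s}$. Applying (2.2) to $\ell^4m_{\ell,s_0}$, we fix $M_0=M_0(d)$ such that the *mass* $\mathcal M:=\mathcal J_{M_0\ell}\,m_{\ell,s_0}$ satisfies
$$\tfrac34m_{\ell,s_0}\le\mathcal M\le2m_{\ell,s_0}.$$
It has range $M_0\ell$ and kernel $O(\ell^{-2-d})$. If $cI\le a\le I$, then $\mathcal L_a+\mathcal M\sim(\ell^{-1}+|\xi|)^2$, and its inverse has order $-2$ at scale $\ell$.

Let $\bar a$ be the Hessian at $v=0$ of
$$v\mapsto-n^{-d}\log\int_{\mathbb R^{\mathbb T}}\exp\Big(-\sum_xV(v+\nabla\zeta)-\tfrac12\zeta\cdot\mathcal M\zeta\Big)d\zeta.$$
Differentiating gives $\bar a\le I$. Since $\sum_xV(v+\nabla\zeta)-\frac\lambda2n^d|v|^2$ is convex in $(v,\zeta)$, Prékopa's theorem gives $\bar a\ge\lambda I$. The dependence of $\bar a$ on $\ell$ and $n$ will be harmless. For $\eta:\mathbb T\to\mathbb R^d$ define
$$\mathcal H(\zeta,\eta):=\sum_x\big(V-\tfrac12\bar a[\cdot]\big)(\eta+\nabla\zeta)+\tfrac12\zeta\cdot(\mathcal L_{\bar a}+\mathcal M)\zeta,\qquad U(\eta):=-\log\int e^{-\mathcal H}d\zeta. \tag{2.3}$$
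By the choice of $\bar a$, the convolution operator $D^2U(0)$ vanishes on constant fields.

For $O\subset\mathbb T$, let $\nu_O$ be the probability measure proportional to $e^{-\mathcal H}d\zeta|_O$, with $\eta$ and $\zeta|_{O^c}$ frozen.

**Lemma 2.2 (the massive measure).** *If $f,g$ are Lipschitz functions of $\zeta$ that depend on sets of sites at distance $t\ge0$, then*
$$|\operatorname{Cov}_{\nu_O}(f,g)|\lesssim\ell^2e^{-ct/\ell}\operatorname{Lip}f\operatorname{Lip}g. \tag{2.4}$$
*If $0\le t\le c\ell^{-2}$ and $\tilde O$ is the $M_0\ell$-neighborhood of $O$, then*
$$\log\nu_O\big[e^{t\|\zeta\|_O^2}\big]\lesssim t\ell^4\big(\#O+\|\eta\|_{\tilde O}^2+\|\zeta\|_{\tilde O\setminus O}^2\big). \tag{2.5}$$

*Proof.* The Hessian of $\mathcal H$ in $\zeta$ is $\mathcal H''=\nabla^*D^2V\nabla+\mathcal M$. Let $w=e^{\tau\varphi/\ell}$, where $\varphi$ is the distance to the sites on which $g$ depends. For a small constant $\tau$ and every field $h$,
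$$(wh)\cdot\mathcal H''(w^{-1}h)\ge\tfrac\lambda2\|\nabla h\|^2+h\cdot\mathcal Mh-C\tau\ell^{-2}\|h\|^2\ge c\ell^{-2}\|h\|^2.$$
Test the Helffer–Sjöstrand equation of Lemma 6.1(iii) with $w^2\mathbf u$. This gives $\|w\mathbf u\|_{L^2(\nu_O)}\lesssim\ell^2\operatorname{Lip}g$, and (2.4) follows.

The $t$-derivative of the left side of (2.5) is the mean of $\|\zeta\|_O^2$ for the Hamiltonian $\mathcal H_t=\mathcal H-t\|\zeta\|_O^2$, whose Hessian is $\gtrsim\ell^{-2}$. By integration by parts, $\zeta|_O\cdot\partial\mathcal H_t$ has mean $\#O$. At $\zeta|_O=0$ we have $\|\partial\mathcal H_t\|_O\lesssim\|\eta\|_{\tilde O}+\|\zeta\|_{\tilde O\setminus O}$. Young's inequality gives (2.5). ∎

## 3. A non-perturbative regime

By translation invariance, $DU(0)$ is a constant field. Put
$$U^\circ(\eta):=U(\eta)-U(0)-DU(0)\cdot\eta,$$
$$\mathcal R:=\theta(\lambda\mathcal L_{\bar a}+\mathcal M)^{-1/2}\nabla^*\bar a,\qquad Q(\eta):=\theta\,\eta\cdot\bar a\eta+\|\mathcal R\eta\|^2.$$

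**Theorem 3.1 (the effective potential).** *For every $\eta$,*
$$U^\circ(\eta)\ge-\tfrac12Q(\eta). \tag{3.1}$$
*If $\|\eta\|_\infty\le\ell^{-1/4}$, then*
$$|U^\circ(\eta)|\lesssim\omega\|\eta\|^2+\ell^{3/2}\|\nabla\eta\|^2. \tag{3.2}$$

### 3.1. High & low pass

**Proof of Theorem 3.1.** The proof has four steps.

**Step 1.** Show (3.1). We have
$$\mathcal H+\tfrac12Q(\eta)=\sum_x\big(V-\tfrac\lambda2\bar a[\cdot]\big)(\eta+\nabla\zeta)+\tfrac12\big\|(\lambda\mathcal L_{\bar a}+\mathcal M)^{1/2}\zeta-\mathcal R\eta\big\|^2,$$
which is convex in $(\zeta,\eta)$. By Prékopa's theorem $U+\frac12Q$ is convex, and (3.1) follows.

**Step 2.** A series for $D^2U$. Put
$$\Gamma:=(\mathcal L_I+\mathcal M)^{-1},\quad\Pi:=\nabla\Gamma\nabla^*,\quad\mathfrak b(v):=v-DV(v),\quad b:=D\mathfrak b,\quad\bar b:=I-\bar a.$$
Then $0\le\Pi\le I$ and $0\le b\le\theta I$. Let $\mathsf W$ be a two-sided Brownian motion in $\mathbb R^{\mathbb T}$. The diffusion $d\zeta=-\Gamma\partial_\zeta\mathcal H\,dt+\sqrt{2\Gamma}\,d\mathsf W$ is reversible for $\nu_{\mathbb T}$. For its stationary solution, $w=\eta+\nabla\zeta$ satisfies
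$$w(t)=(I-\Pi\bar b)\eta+\int_{-\infty}^te^{s-t}\,\Pi\,\mathfrak b(w(s))\,ds+\int_{-\infty}^te^{s-t}\,\nabla\sqrt{2\Gamma}\,d\mathsf W_s.$$
The map $\Pi\mathfrak b$ is a $\theta$-contraction. Hence this equation determines $w$, and $w(t)$ is $C$-Lipschitz both in $\eta$ and in Cameron–Martin shifts of $\mathsf W$, uniformly in $t$. It is also differentiable in $\eta$.

Let $0=t_1>t_2>\cdots$ have independent standard exponential spacings, independent of $\mathsf W$. Write $b_i$ for multiplication by $b(w(t_i))$, and set
$$\mathsf B_{i,j}:=b_i\Pi b_{i+1}\cdots\Pi b_j,\qquad T_\eta:=\sum_{j\ge1}\mathbb E\,\mathsf B_{1,j}.$$
Solving the linearized equation by iteration gives
$$\mathbb E[b(w)D_\eta w]=T_\eta(I-\Pi\bar b),\qquad\mathbb E[D_\eta w]=(I+\Pi T_\eta)(I-\Pi\bar b).$$
Since $DU=\mathbb E[\bar bw-\mathfrak b(w)]$, we obtain
$$D^2U(\eta)=\big(\bar b+\bar b\Pi T_\eta-T_\eta\big)(I-\Pi\bar b). \tag{3.3}$$

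**Step 3.** Suboptimal bounds. In the definition of $T_\eta$, replace the function $b$ by its mollification at scale $\ell^{-1/8}$, leaving $w$ unchanged. This changes $T_\eta$ by $O(\ell^{-\gamma/8})=O(\omega)$ in operator norm. We may therefore assume $\operatorname{Lip}b\lesssim\ell^{1/8}$, with (3.3) holding up to $O(\omega)$.

By (2.1), $\|\Pi\|_{\infty\to\infty}\lesssim\log\ell$. Changing one factor at a time, we find for two paths $w,w'$
$$\big|f\cdot(\mathsf B_{1,j}(w)-\mathsf B_{1,j}(w'))g\big|\le(C\log\ell)^j\ell^{1/8}\sup_t\|w-w'\|\,\|f\|\,\|g\|_\infty, \tag{3.4}$$
and likewise with the roles of the two norms exchanged. We also have $\|\mathsf B_{1,j}\|_{2\to2}\le\theta^j$. Splitting the sum at $j=(\log\ell)^{2/3}$ shows
$$\sum_{j\ge1}\min\big\{\theta^j,(C\log\ell)^{j+1}\ell^{-1/8}\big\}\le\omega. \tag{3.5}$$
Take $f=g=(I-\Pi\bar b)\eta$ in (3.4). If $\|\eta\|_\infty\le\ell^{-1/4}$, then (3.3) and (3.5) give
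$$\big|\eta\cdot(D^2U(t\eta)-D^2U(0))\eta\big|\lesssim\omega\|\eta\|^2\qquad(0\le t\le1). \tag{3.6}$$

**Step 4.** The symbol of $D^2U(0)$. Let $\eta=0$, so that $w$ is stationary in space and time. Let $\mathsf S$ be the low pass filter with symbol $\chi(\ell^{1/2}\xi)$. Define $\mathsf B^>_{1,j}$ and $T_>$ by replacing $\Pi$ with its high pass $\Pi_>:=(I-\mathsf S)\Pi$. Since $\Pi_>$ has order $0$ at scale $\ell^{1/2}$, the bounds of Step 3 remain valid. Expanding at the first low pass factor gives
$$\mathsf B_{1,j}=\mathsf B^>_{1,j}+\sum_{i<j}\mathsf B^>_{1,i}\,\mathsf S\Pi\,\mathsf B_{i+1,j}. \tag{3.7}$$

Condition on the times $t_i$, and let $e$ be a plane wave of unit amplitude and frequency $|\xi|\le\ell^{-3/4}$. We have $\|\mathsf S\delta_x\|\lesssim\ell^{-d/4}$. Thus (3.4), the Gaussian Poincaré inequality and the $\ell^2$ bound yield
$$\Big(n^{-d}\sum_x\operatorname{Var}\big(\bar e\cdot\mathsf B^>_{1,i}\mathsf S\delta_x\big)\Big)^{1/2}\lesssim\min\big\{\theta^i,(C\log\ell)^i\ell^{-1/8}\big\}.$$
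Test (3.7) with two such waves. By the Cauchy–Schwarz inequality and (3.5), replacing each $\mathsf B^>_{1,i}$ by its conditional mean costs $O(\omega)$ in total. The conditional means of $\mathsf B^>_{1,i}$ and $\mathsf B_{i+1,j}$ depend on disjoint sets of spacings. Since $\mathsf S(\xi)=1$, we arrive at
$$T_0(\xi)=T_>(\xi)\big(I+\Pi(\xi)T_0(\xi)\big)+O(\omega). \tag{3.8}$$

By (2.1), the kernel of $\mathbb E\,\mathsf B^>_{1,j}$ has first moment at most $(C\log\ell)^j\ell^{1/2}$. So $T_>(\xi)=T_>(0)+O(\omega)$, again by (3.5). At $\xi=0$ the symbols of both $\Pi$ and $D^2U(0)$ vanish, so (3.3) and (3.8) give $T_>(0)=\bar b+O(\omega)$. Inserting (3.8) into (3.3), we see that the symbol of $D^2U(0)$ is $O(\omega)$ for $|\xi|\le\ell^{-3/4}$. Elsewhere it is bounded, hence $O(\ell^{3/2}|\xi|^2)$. Together with (3.6), this proves (3.2). ∎

### 3.2. Localization

**Proposition 3.2.** *Let $(\varpi_B)$ be independent uniform variables indexed by the cells, with expectation $\mathbf E$. There exist a constant $C_1$, a function $\tilde U(\eta)$, and functions $e_B\in\mathbb R$ and $\zeta^*\in\mathbb R^{\mathbb T}$ of $(\eta,\varpi)$, covariant under translations by $4R\mathbb Z^d$, such that*
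$$\int\Phi(\zeta)e^{-\mathcal H(\zeta,\eta)}d\zeta=e^{-\tilde U(\eta)}\,\mathbf E\Big[\Phi(\zeta^*)\prod_Be^{e_B}\Big] \tag{3.9}$$
*for all integrable $\Phi$. The function $\tilde U$ is a sum over cells $B$ of functions of $\eta|_{B^{(2)}}$. Both $e_B$ and $\zeta^*|_{B^{(1)}}$ depend only on $(\eta,\varpi)$ in $B^{(j_0)}$. For every set $Y$ of cells,*
$$\log\mathbf E\exp\sum_{B\in Y}\big(\ell|e_B|+\ell^{-C_1}\|\zeta^*\|^2_{B^{(1)}}\big)\le\ell^{-1}\big(|Y|+\|\eta\|^2_{Y^{(j_0)}}\big). \tag{3.10}$$
*If $\eta$ vanishes outside $Y$, then*
$$|\tilde U(\eta)-\tilde U(0)-U(\eta)+U(0)|\lesssim\ell^{-1}\big(|Y|+\|\eta\|^2\big). \tag{3.11}$$

*Proof.* **Step 1.** Construction. We work in an arbitrary union $\Lambda$ of cells, with $\zeta=0$ outside $\Lambda$; the objects in the statement correspond to $\Lambda=\mathbb T$. Color the cells by their position modulo $4$, using $J=4^d$ colors. Let $\Lambda_j$ consist of the cells of $\Lambda$ with color at most $j$. For $B\subset\Lambda$ of color $j$, put $O_B:=\Lambda_j\cap B^{(1)}$ and
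$$\mathsf r_B(\zeta,\eta):=\frac{\int e^{-\mathcal H}\,d\zeta|_{O_B}}{\int e^{-\mathcal H}\big|_{\zeta=0\text{ on }B}\;d\zeta|_{O_B\setminus B}}.$$
This ratio depends only on the data in $B^{(2)}$.

Let $\zeta^0=0$. Obtain $\zeta^j$ from $\zeta^{j-1}$ by resampling on $O_B$ according to $\nu_{O_B}$, using $\varpi_B$, for every $B$ of color $j$. Call this transition operator $\mathsf P_j$. No term of $\mathcal H$ couples two of these sets $O_B$. Therefore
$$\int_{\mathbb R^{\Lambda_j}}\Phi\,e^{-\mathcal H}=\int_{\mathbb R^{\Lambda_{j-1}}}(\mathsf P_j\Phi)\prod_{B\text{ of color }j}\mathsf r_B\;e^{-\mathcal H},$$
as one sees by integrating first over the variables in $\bigcup O_B$ on both sides. Iterating gives (3.9) in $\Lambda$, with
$$\zeta^*:=\zeta^J,\qquad\tilde U^\Lambda(\eta):=\mathcal H(0,\eta)-\sum_B\log\mathsf r_B(0,\eta),\qquad e_B:=\log\frac{\mathsf r_B(\zeta^{j-1},\eta)}{\mathsf r_B(0,\eta)}.$$
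Each step enlarges the domain of dependence by at most three layers of cells, which gives the stated locality.

**Step 2.** Show (3.10), for every $\Lambda$. The field $\zeta^{j-1}$ vanishes on $B^{(1)}\setminus O_B$, so it enters $\mathsf r_B$ only through sites $y\notin B^{(1)}$. For such $y$, put $G:=\nu_{O_B\setminus B}[\partial_{\zeta(y)}\mathcal H]$, viewed as a function of $\zeta|_B$. Then
$$\partial_{\zeta(y)}\log\mathsf r_B=G(0)-\nu_{O_B}[G].$$
For $x\in B$, (2.4) gives
$$|\partial_{\zeta(x)}G|=|\operatorname{Cov}(\partial_{\zeta(x)}\mathcal H,\partial_{\zeta(y)}\mathcal H)|\lesssim\ell^2e^{-cM}.$$
With (2.5), it follows that
$$|e_B|\le\ell^Ce^{-cM}\big(1+\|\eta\|^2_{B^{(2)}}+\|\zeta^{j-1}\|^2_{B^{(2)}}\big).$$
The resamplings within one step are conditionally independent. Applying (2.5) successively for $j=J,\dots,1$, we get for $t\le\ell^{-C}$
$$\log\mathbf E\exp\Big(t\sum_j\|\zeta^j\|^2_{Y^{(2)}}\Big)\le t\ell^C\big(|Y|+\|\eta\|^2_{Y^{(j_0)}}\big).$$
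Since $e^{-cM}$ decays faster than any power of $\ell$, (3.10) follows for large $C_1$.

**Step 3.** Show (3.11). Take $\Lambda=Y^{(3)}$ and $U^\Lambda:=-\log\int_{\mathbb R^\Lambda}e^{-\mathcal H}$. The ratios that depend on $\eta$ are the same for $\Lambda$ and for $\mathbb T$. Thus $\tilde U(\eta)-\tilde U(0)=\tilde U^\Lambda(\eta)-\tilde U^\Lambda(0)$. By (3.9), (3.10) and Jensen's inequality, $|\tilde U^\Lambda-U^\Lambda|$ is bounded by the right side of (3.11), both at $\eta$ and at $0$.

It remains to compare $U^\Lambda$ with $U$. Conditioning on $\zeta|_{\Lambda^c}$ and using (2.4), we have for $x\in Y$
$$|\partial_{\eta(x)}(U-U^\Lambda)|\lesssim\ell^2\sum_{y\notin\Lambda}e^{-c|x-y|/\ell}\,\nu_{\mathbb T}|\zeta(y)|.$$
The mean $m:=\nu_{\mathbb T}[\zeta]$ vanishes at $\eta=0$, because it is then constant and the spatial average of $\zeta$ is a centered Gaussian. Hence (2.4) gives $\|m\|\lesssim\ell^2\|\eta\|$ and $\nu_{\mathbb T}|\zeta(y)|\le C\ell+|m(y)|$. Integrate along $t\eta$, $0\le t\le1$, and use $|x-y|\ge R$ and Young's convolution inequality. The resulting error is at most $\ell^Ce^{-cM}(|Y|+\|\eta\|^2)$. ∎

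## 4. Gaussian estimates

Put $r_{-1}:=\ell$ and $r_k:=R_k/M_1$ for $k\ge0$. The constant $M_1$ is fixed in the next proof, and we assume $L\ge4M_1$. The letter $q$ denotes a complex symmetric matrix with $|q|\le c_L$.

**Proposition 4.1 (finite range decomposition).** *There are positive even symbols $\mathsf C_0,\dots,\mathsf C_{N+1}$, and even symbols $\mathsf C^q_k=\mathsf C_k+\dot{\mathsf C}_k$ for $1\le k\le N+1$, continuous in $q$, with the following properties. At nonzero frequencies, with $\mathsf G:=\sum_{k\ge1}\mathsf C_k$,*
$$\mathcal L_{\bar a}^{-1}=(\mathcal L_{\bar a}+\mathcal M)^{-1}+\mathsf C_0+\mathsf G,\qquad\sum_{k\ge1}\mathsf C_k^q=(\mathsf G^{-1}+\mathcal L_q)^{-1}. \tag{4.1}$$
*For $k\le N$, both $\mathsf C_k$ and $\mathsf C_k^q$ have range at most $R_k/8$. At all frequencies of $\mathbb T$,*
$$\mathsf C_k\sim(r_k^{-2}+|\xi|^2)^{-1}[r_{k-1}\xi]^{2-2s},\qquad|\dot{\mathsf C}_k|\le C_L|q|\,r_k^2[r_k\xi]^{2-4s_2}, \tag{4.2}$$
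*where $s=s_0$ for $k=0$ and $s=s_2$ for $k\ge1$.*

*Proof.* Let $\mathcal M_{-1}:=\mathcal M$, $\mathcal M_k:=m_{r_k,s_2}$ and $\Gamma_k:=(\mathcal L_{\bar a}+\mathcal M_k)^{-1}$. Since $\mathcal M_k\le\frac13\mathcal M_{k-1}$, the symbol
$$\Gamma_k-\Gamma_{k-1}=(\mathcal M_{k-1}-\mathcal M_k)\Gamma_k\Gamma_{k-1}$$
satisfies the first estimate in (4.2). For $k\le N$, define
$$\mathsf C_0+\dots+\mathsf C_k:=\mathcal J_{R_k/8}(\Gamma_k-\Gamma_{-1}).$$
By (2.2), the truncation error is $O(M_1^{-1}r_k^2[r_k\xi]^{-2s_2})$. For large $M_1$, this is a small fraction of both $\Gamma_k-\Gamma_{k-1}$ and $\Gamma_{k+1}-\Gamma_k$. Define $\mathsf C_{N+1}$ by (4.1) and $\mathsf C_{N+1}(0):=r_{N+1}^2$. As $r_{N+1}\ge n$, the first estimate holds for all $k$.

The first identity in (4.1) defines $\mathsf G$ for all $\xi\ne0$. Put $\dot{\mathsf G}:=-\mathcal L_q\mathsf G^2/(1+\mathcal L_q\mathsf G)$. Then
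$$|\dot{\mathsf G}|\lesssim|q||\xi|^{-2}[r_0\xi]^{4-4s_2},\qquad|\partial^\alpha\dot{\mathsf G}|\lesssim_\alpha|q||\xi|^{-2-|\alpha|}.$$
For $1\le k\le N$, define
$$\dot{\mathsf C}_1+\dots+\dot{\mathsf C}_k:=\mathcal J_{R_k/8}\big((1-\chi(r_k\xi))\dot{\mathsf G}\big).$$
Let $\dot{\mathsf C}_{N+1}$ be the rest of $\dot{\mathsf G}$, with value $0$ at $\xi=0$. The second estimate follows from these bounds and (2.2). ∎

We write $\|\zeta\|^2_{\mathsf C_k}:=\bar\zeta\cdot\mathsf C_k^{-1}\zeta$. By (4.2),
$$\|\zeta\|^2_{\mathsf C_k}\sim r_k^{-2}\|\zeta\|^2+\sum_{j=1}^sr_{k-1}^{2j-2}\|\nabla^j\zeta\|^2. \tag{4.3}$$
For a positive matrix $\mathsf C$ with principal submatrix $\mathsf C_S$, we shall use the identity
$$f\cdot\mathsf C_S^{-1}f=\min\{\|\zeta\|^2_{\mathsf C}:\zeta|_S=f\}. \tag{4.4}$$

### 4.1. Complex covariances

Let $\mu_k$ be the centered Gaussian measure with covariance $\mathsf C_k$. Let $\mu_k^q$ be the complex measure on $\mathbb R^{\mathbb T}$ of total mass $1$ that is proportional to $e^{-\zeta\cdot(\mathsf C_k^q)^{-1}\zeta/2}d\zeta$. Its Fourier transform is $e^{-f\cdot\mathsf C^q_kf/2}$. Consequently covariances add under convolution, marginals correspond to principal submatrices, and integrals factorize over sets at distance greater than the range.

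Put $\kappa:=1-\lambda/4$ and $p:=1/\kappa$, with conjugate exponent $p'$.

**Lemma 4.2.** *Let $k\ge1$. If $\Phi$ depends only on the field in $m$ $k$-blocks, then*
$$\Big|\int\Phi\,d\mu_k^q\Big|\le2^m\|\Phi\|_{L^p(\mu_k)}.$$
*Moreover, $q\mapsto d\mu_k^q/d\mu_k$ is continuous into $L^{p'}(\mu_k)$.*

*Proof.* Let $S$ be the union of the blocks, drop the index $k$ on the covariances, and put $\Theta:=\mathsf C_S^{-1/2}\dot{\mathsf C}_S\mathsf C_S^{-1/2}$. By (4.2), $\|\Theta\|\le C_L|q|$.

Let $\zeta'$ be Gaussian with covariance $\mathsf C':=r_k^2[r_k\xi]^{2-4s_2}$. Let $\vartheta$ be a cut-off at scale $R_k$ that equals $1$ on $S$. The real and imaginary parts of $\dot{\mathsf C}$ lie between $\pm C_L|q|\mathsf C'$. By (4.3) and (4.4), the trace norm of $\Theta$ therefore satisfies
$$\|\Theta\|_1\le C_L|q|\operatorname{Tr}(\mathsf C_S^{-1}\mathsf C'_S)\le C_L|q|\,\mathbb E\|\vartheta\zeta'\|^2_{\mathsf C}\le C_L|q|m,$$
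where we used $2s_2-2>d$.

In standard Gaussian coordinates $y$, the relative density of the two marginals on $S$ is
$$\det(I+\Theta)^{-1/2}\exp\big(\tfrac12y\cdot\Theta(I+\Theta)^{-1}y\big).$$
For small $c_L$, its $L^{2p'}$ norm is at most $e^{C\|\Theta\|_1}\le2^m$. Hölder's inequality gives the estimate. The case $S=\mathbb T$ gives the continuity. ∎

### 4.2. Weights

For $S\subset\mathbb T$, let $S'$ be its $2R$-neighborhood. Put
$$\mathcal D^S(\psi):=\|\nabla\psi\|_S^2,\qquad\mathcal N^S_{-1}(\psi):=\ell^2\|\nabla^2\psi\|_S^2,\qquad\mathcal N_k^S(\psi):=\sum_{j=2}^{s_1}r_k^{2j-2}\|\nabla^j\psi\|_S^2\quad(k\ge0).$$
Let $\tilde{\mathcal R}$ be $\mathcal R$ with its kernel restricted to $|x|\le R$, and put
$$Q^S(\psi):=\sum_{x\in S}\big(\theta\bar a[\nabla\psi]+|\tilde{\mathcal R}\nabla\psi|^2\big).$$

Suppose that $0\le\vartheta\le1$ and $|\nabla\vartheta|\lesssim R^{-1}$. Since $\mathcal R$ has order $0$ at scale $\ell$, (2.1) shows that $\mathcal R-\tilde{\mathcal R}$ and $[\tilde{\mathcal R},\vartheta]$ have norm $O(M^{-1})$. Hence $Q^S\lesssim\mathcal D^{S'}$. If $S$ contains the $R$-neighborhood of $\operatorname{supp}\vartheta$, then also
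$$Q(\vartheta\nabla\psi)\le Q^S(\psi)+CM^{-1}\mathcal D^S(\psi),\qquad Q^{\mathbb T}(\psi)\le Q(\nabla\psi)+CM^{-1}\mathcal D^{\mathbb T}(\psi). \tag{4.5}$$

For a quadratic form $\mathcal A$, let $\mathcal T_k\mathcal A(\psi):=\sup_\zeta\{\mathcal A(\psi+\zeta)-\kappa\|\zeta\|^2_{\mathsf C_k}\}$. With a small $\delta>0$, define for $0\le k\le N+1$
$$\begin{aligned}W_{-1}^S&:=Q^S+\delta(\mathcal D^S+\mathcal N_{-1}^S),\\ W_k^S&:=\mathcal T_k\big(W_{k-1}^S+\delta2^{-k}\mathcal D^S\big)+\delta\big(2^{-k}\mathcal D^S+\mathcal N_k^S\big).\end{aligned} \tag{4.6}$$

**Lemma 4.3.** *One can fix $\delta$, independently of $L$ and $\ell$, such that the following hold.*

- *(a) $W_k^S$ is a quadratic form, increasing in $S$, and $\delta(\mathcal D^S+\mathcal N_k^S)\le W_k^S\lesssim\mathcal D^{S'}+\mathcal N_k^S$.*
- *(b) $W_k^{S_1\cup S_2}=W_k^{S_1}+W_k^{S_2}$ if $0\le k\le N$ and $\operatorname{dist}(S_1,S_2)\ge R_k/2$.*
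- *(c) $\mu_k[W_{k-1}^S]\lesssim r_{k-1}^{-d}\,\#S'$.*
- *(d) If $0\le\mathcal A\le W_{k-1}^{\mathbb T}+\delta2^{-k}\mathcal D^{\mathbb T}$, then $\mathcal T_k\mathcal A\lesssim\mathcal A$ and*
$$\big\|e^{\mathcal A(\psi+\cdot)/2}\big\|_{L^p(\mu_k)}\le\exp\big(C\mu_k[\mathcal A]+\tfrac12\mathcal T_k\mathcal A(\psi)\big).$$

*Proof.* **Step 1.** Reduction. Put $\psi_j:=\psi+\zeta_{j+1}+\dots+\zeta_k$ and $\Sigma:=\sum_{i=0}^k\|\zeta_i\|^2_{\mathsf C_i}$. Unrolling (4.6) gives $W_k^S(\psi)=\sup_{\zeta_0,\dots,\zeta_k}\{\mathcal Q^S(\zeta,\psi)-\kappa\Sigma\}$, where
$$\mathcal Q^S(\zeta,\psi):=W_{-1}^S(\psi_{-1})+\delta\sum_{j=0}^k\Big(2^{-j}\mathcal D^S(\psi_{j-1})+2^{-j}\mathcal D^S(\psi_j)+\mathcal N_j^S(\psi_j)\Big).$$
We claim that, with $\kappa':=1-\lambda/2<\kappa$,
$$\mathcal Q^{\mathbb T}(\zeta,0)\le\kappa'\Sigma. \tag{4.7}$$

Admit this for now. Then $\mathcal Q^S(\zeta,\psi)\le\frac\kappa{\kappa'}\mathcal Q^S(\zeta,0)+C\mathcal Q^S(0,\psi)$ gives the upper bound in (a), because $\mathcal N_j^S\le(r_j/r_k)^2\mathcal N_k^S$. The lower bound follows by taking $\zeta=0$.

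Property (b) follows from (4.4), since each $\mathsf C_j$ with $j\le k$ is block diagonal on $S_1'\cup S_2'$. Property (c) follows from (a) and (4.2), as $s_0-2>d/2$ and $s_2-s_1>d/2$.

In (d), (4.7) gives $\mathcal A(\zeta)\le\kappa'\|\zeta\|^2_{\mathsf C_k}$, so $\mathcal T_k\mathcal A\lesssim\mathcal A$ as above. The $L^p$ norm equals $\det(I-p\,\mathsf C_k\mathcal A)^{-1/(2p)}e^{\mathcal T_k\mathcal A(\psi)/2}$. The stated bound follows because $p\kappa'<1$.

**Step 2.** Show (4.7). Let $\psi=0$. By the Cauchy–Schwarz inequality at each frequency,
$$|\hat\psi_j|^2\le\Big(\sum_{i\ge0}\mathsf C_i\Big)\sum_i\frac{|\hat\zeta_i|^2}{\mathsf C_i},\qquad\sum_{i\ge0}\mathsf C_i=\frac{\mathcal M}{\mathcal L_{\bar a}(\mathcal L_{\bar a}+\mathcal M)}\quad(\xi\ne0).$$
The form $\psi\mapsto Q(\nabla\psi)$ has symbol $\theta\mathcal L_{\bar a}(\mathcal L_{\bar a}+\mathcal M)/(\lambda\mathcal L_{\bar a}+\mathcal M)$. Hence $Q(\nabla\psi_{-1})\le\theta\Sigma$ and $\mathcal D^{\mathbb T}(\psi_j)\lesssim\Sigma$.

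By (4.3), $\mathcal N_j^{\mathbb T}(\zeta_i)^{1/2}\lesssim2^{j-i}\|\zeta_i\|_{\mathsf C_i}$ for $i>j$. Young's inequality gives $\sum_j\mathcal N^{\mathbb T}_j(\psi_j)\lesssim\Sigma$. With (4.5) we obtain $\mathcal Q^{\mathbb T}(\zeta,0)\le(\theta+CM^{-1}+C\delta)\Sigma$, which proves (4.7). ∎

## 5. Renormalization

Two blocks are adjacent if they touch, possibly at a corner. For a set $X$ of $k$-blocks, $X^+$ is its $R_k/4$-neighborhood. Put
$$\mathcal B_k:=\big\{f:\mathbb T\to\mathbb C\ :\ \|\nabla^jf\|_\infty<R_k^{1-j-d/2}\text{ for }0\le j\le s_0\big\}.$$
Since $d\ge2$, we have $\mathcal B_{k+1}\subset\mathcal B_k$.

An *activity of level $k$* assigns to each set $X$ of $k$-blocks a holomorphic function $K(X,\varphi)$ on $\mathbb R^{\mathbb T}+\mathcal B_k$, with three properties:

- $K(X,\varphi)$ depends only on $\nabla\varphi|_{X^+}$;
- $K$ is covariant under translations by $R_k\mathbb Z^d$;
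- $K(\emptyset)=1$, and $K(X)$ is the product of its values on the components of $X$.

With a parameter $A\ge1$, set
$$\Xi[K]:=\sum_XK(X),\qquad\|K\|_k:=\sup A^{|X|}\,|K(X,\psi+f)|\,e^{-\frac12W_k^{X^+}(\psi)}.$$
The supremum is over connected $X\ne\emptyset$, real $\psi$ and $f\in\mathcal B_k$.

### 5.1. The initial step

**Proposition 5.1.** *Let $\|F\|_*\le\ell^{-C_1-d-4}$, and put*
$$\mathcal Z(\psi):=\int\exp\Big(-\mathcal H(\zeta,\nabla\psi)-\sum_xF_x(\nabla\psi+\nabla\zeta)\Big)d\zeta.$$
*If $\ell$ is large in terms of $A$, there is an activity $K_0$ of level $0$ with*
$$\int\mathcal Z(\psi+\zeta)\,d\mu_0(\zeta)=e^{-\tilde U(0)}\,\Xi[K_0](\psi),\qquad\|K_0\|_0\lesssim A\omega^{1/2}.$$

*Proof.* **Step 1.** Good and bad cells. Let $(\chi_B)$ be a translation covariant partition of unity with $|\nabla\chi_B|\lesssim R^{-1}$, each $\chi_B$ supported within distance $R/2$ of the cell $B$. For a set $Y$ of cells, put
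$$\eta_Y:=\sum_{B\in Y}\chi_B\nabla\psi,\qquad\mathcal G(Y):=\tilde U(\eta_Y)-\tilde U(0)-DU(0)\cdot\eta_Y.$$
Then $\mathcal G(\mathbb T)=\tilde U(\nabla\psi)-\tilde U(0)$. By Möbius inversion,
$$\mathcal G(Y)=\sum_{\emptyset\ne I\subset Y}u_I,\qquad u_I:=\sum_{Y\subset I}(-1)^{|I\setminus Y|}\mathcal G(Y).$$
Since $\tilde U$ has finite range, $u_I=0$ unless $I\subset B^{(3)}$ for some cell $B$.

Call a cell $B$ *bad* if $(\mathcal D^B+\mathcal N_{-1}^B)(\psi)>M^{d+1}$, and let $P$ be the set of bad cells. If $u_I\ne0$ and $I\not\subset P^{(7)}$, then $I^{(1)}$ contains no bad cell. For $Y\subset I$ we then have
$$\|\eta_Y\|^2+\ell^2\|\nabla\eta_Y\|^2\lesssim M^{d+1},\qquad\|\eta_Y\|_\infty^2\le2\|\eta_Y\|\|\nabla\eta_Y\|\le\ell^{-1/2}.$$
So (3.2) and (3.11) give $|u_I|\le\omega^{1/2}$.

**Step 2.** The expansion. Assign to each such $I$ one of its cells $B(I)$, covariantly under translations. Using Proposition 3.2 with $\eta=\nabla\psi$, put
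$$\Upsilon_B:=\sum_{x\in B}F_x(\nabla\psi+\nabla\zeta^*)-e_B+\sum_{I:\,B(I)=B}u_I\,\mathbf 1_{I\not\subset P^{(7)}}.$$
By (3.9), $e^{\tilde U(0)}\mathcal Z=e^{-\mathcal G(P^{(7)})}\mathbf E\prod_Be^{-\Upsilon_B}$. This is the sum of the terms
$$\Phi:=(-1)^{|P_2|}\,\mathbf 1_{P_1\cup P_2\subset P}\;e^{-\mathcal G(P_1^{(7)})}\;\mathbf E\prod_{B\in Y}\big(e^{-\Upsilon_B}-1\big)$$
over all triples $(P_1,P_2,Y)$ of sets of cells with $P_1\cap P_2=\emptyset$. Indeed, the sum over $P_2$ vanishes unless $P_1=P$.

Let $K_0(X,\psi)$ be the sum of $\int\Phi(\psi+\zeta)\,d\mu_0$ over the triples for which $X$ is the set of $0$-blocks meeting $P_1\cup P_2\cup Y$. Each such $\Phi$ involves only $\nabla\psi$ and $\varpi$ in $X^+$. The finite ranges of $\mathcal G$ and $\mathsf C_0$ and the independence of the $\varpi_B$ show that $K_0$ factorizes over components.

**Step 3.** The bound. Let $m:=|P_1|+|P_2|$ and $S:=(P_1\cup P_2)^{(9)}$. By (3.1), (3.11) and (4.5),
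$$-\mathcal G(P_1^{(7)})\le\tfrac12Q^S+CM^{-1}\mathcal D^S+m.$$
The indicator is at most $\exp\big(\frac\delta4(\mathcal D^S+\mathcal N^S_{-1}-M^{d+1}m)\big)$. We also use
$$|e^h-1|\le t\,e^{|h|/t}\qquad(0<t\le1) \tag{5.1}$$
with $t=\omega^{1/2}$, followed by (3.10) and the assumption on $F$. This gives
$$|\Phi|\le e^{-cM^{d+1}m}(C\omega^{1/2})^{|Y|}e^{\mathcal A/2},\qquad\mathcal A:=W_{-1}^S+4\ell^{-1}\mathcal D^{X^+}.$$
By Lemma 4.3(c), $\mu_0[\mathcal A]\lesssim M^dm+|X|$. The gain $e^{-cM^{d+1}m}$ outweighs the resulting loss $e^{CM^dm}$. Since $m+|Y|\ge|X|$, Lemma 4.3(d) yields
$$\|\Phi(\psi+\cdot)\|_{L^p(\mu_0)}\le(C\omega^{1/2})^{|X|}e^{\frac12W_0^{X^+}(\psi)}.$$

Finally, let $\tilde f:=\vartheta f$, where $\vartheta$ is a cut-off at scale $R_0$ that equals $1$ near $X^+$. For real $f$,
$$\int\Phi(\psi+f+\zeta)\,d\mu_0=\int\Phi(\psi+\zeta)\exp\big(\zeta\cdot\mathsf C_0^{-1}\tilde f-\tfrac12\tilde f\cdot\mathsf C_0^{-1}\tilde f\big)d\mu_0.$$
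The right side is entire in $f$ and provides the holomorphic extension. For $f\in\mathcal B_0$, (4.3) gives $\|\tilde f\|^2_{\mathsf C_0}\lesssim|X|$, so the exponential has $L^{p'}$ norm at most $C^{|X|}$. There are at most $C^{|X|}$ triples for each $X$, and the bound on $\|K_0\|_0$ follows. ∎

### 5.2. From one scale to the next

**Proposition 5.2.** *There exist $L,A,C_2$ and $\varepsilon_1>0$, independent of $\ell$ and $N$, with the following property. Let $0\le k<N$ and $|q|\le\varepsilon_1$. Let $K$ be an activity of level $k$ and $q'$ a complex symmetric matrix, with*
$$\mathfrak e:=|q'|+\|K\|_k\le\varepsilon_12^{-k}.$$
*Then there are an activity $K'$ of level $k+1$, a complex symmetric matrix $\hat q$ and a number $\mathfrak z\ne0$ such that*
$$\int e^{\frac12(\psi+\zeta)\cdot\mathcal L_{q'}(\psi+\zeta)}\,\Xi[K](\psi+\zeta)\,d\mu^q_{k+1}(\zeta)=\mathfrak z\,e^{\frac12\psi\cdot\mathcal L_{q'+\hat q}\psi}\,\Xi[K'](\psi), \tag{5.2}$$
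$$|\hat q|\le C_2\|K\|_k,\qquad\|K'\|_{k+1}\le\tfrac1{16}\|K\|_k+C_24^k\mathfrak e^2. \tag{5.3}$$
*The matrix $\hat q$ and the values of $K'$ are continuous in $(q,q',K)$, where $K$ converges pointwise within the stated ball.*

*Proof.* We write $\mathbb E^q$ for integration in $\zeta$ against $\mu_{k+1}^q$, and put $\mathfrak k:=A^{-1}\|K\|_k$. The parameters are chosen in the order $L$, $A$, $\varepsilon_1$.

**Step 1.** Reblocking. Call a nonempty connected set $X$ of $k$-blocks *small* if $|X|\le2^{d+2}$, and *large* otherwise. For small $X$, choose a block $B_X\in X$ covariantly, and let $\pi(X)$ be the $(k+1)$-block containing $B_X$. For large $X$, let $\pi(X):=\bar X$, the set of $(k+1)$-blocks meeting $X$. For general $X$, let $\pi(X)$ be the union over its components.

A walk of length $2|X|$ visits all of a connected set $X$, and any $L$ consecutive blocks of this walk meet at most $2^d$ blocks of level $k+1$. For large $L$ we therefore have
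$$|\pi(X)|\le2^d(1+2|X|/L)\le|X|/2\qquad(X\text{ large}). \tag{5.4}$$

Let $B^*$ be the cube concentric with the $k$-block $B$ and of side $(2^{d+3}+3)R_k$. For large $L$ we have $B^*\subset(B')^+$, where $B'$ is the $(k+1)$-block containing $B$. In particular $X^+\subset\pi(X)^+$ for every $X$.

**Step 2.** The local part of the small sets. Put
$$g_B(\varphi):=\sum_{X\text{ small},\,B_X=B}\mathbb E^qK(X,\varphi+\zeta),\qquad|\varphi|_B:=\max_{1\le j\le s_0}R_k^{d/2+j-1}\sup_{B^*}|\nabla^j\varphi|.$$
For real $\psi$ and $f\in\mathcal B_k$, Lemmas 4.2 and 4.3 give
$$|g_B(\psi+f)|\lesssim\mathfrak k\,E_B(\psi),\qquad E_B:=\exp\big(C(\mathcal D^{B^*}+\mathcal N_k^{B^*})\big). \tag{5.5}$$
The constants here do not depend on $L$ or $A$.

If $|\varphi|_B\le c$, we can subtract a constant from $\varphi$ and cut it off so as to land in $\mathcal B_k$, without changing the gradients on which $g_B$ depends. By Cauchy's estimates, the derivatives $g',g''$ of $g_B$ at $0$ are thus $O(\mathfrak k)$ with respect to $|\cdot|_B$. Moreover, for $\varphi=\psi+f$,
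$$\big|g_B(\varphi)-g_B(0)-g'(\varphi)-\tfrac12g''(\varphi,\varphi)\big|\lesssim\mathfrak k\,|\varphi|_B^3\,E_B(\psi). \tag{5.6}$$
For $|\varphi|_B\le c/2$ this is again Cauchy's estimate; otherwise it follows from (5.5).

Let $\mathsf p_j\varphi$ be the polynomial on $B^*$ of degree at most $j$ such that $\sum_{x\in B}\nabla^\alpha(\varphi-\mathsf p_j\varphi)=0$ for $|\alpha|\le j$. Define $\hat q$ by $R_k^d\,\hat q[v]=g''(v\cdot x,v\cdot x)$, so that $|\hat q|\lesssim\mathfrak k$. Set
$$\operatorname{Loc}_B(\varphi):=g_B(0)+g'(\mathsf p_d\varphi)+\tfrac12\sum_{x\in B}\hat q[\nabla\varphi].$$
The middle term is a combination of the sums $\sum_{x\in B}\nabla^\alpha\varphi$ with $1\le|\alpha|\le d$. Its coefficients are $O(\mathfrak kR_k^{|\alpha|-1-d/2})$. Like $\hat q$, they do not depend on $B$. Hence
$$\sum_B\operatorname{Loc}_B(\varphi)=\text{const}+\tfrac12\varphi\cdot\mathcal L_{\hat q}\varphi. \tag{5.7}$$

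**Step 3.** Contraction of the small sets. Let $\varphi=\psi+f$ with $f\in\mathcal B_{k+1}$, and put $m:=1+\big((\mathcal D+\mathcal N_{k+1})^{(B')^+}(\psi)\big)^{1/2}$. Since $s_1=s_0+d$, the discrete Sobolev inequality gives $|\nabla^j\varphi|\lesssim R_{k+1}^{1-j-d/2}m$ on $(B')^+$ for $1\le j\le s_0$. Therefore
$$|\varphi|_B\lesssim L^{-d/2}m,\qquad|\varphi-\mathsf p_j\varphi|_B\lesssim L^{-d/2-j}m\quad(j=1,d),\qquad E_B(\psi)\le e^{CL^{-2}m^2}.$$
The forms $g''(\varphi,\varphi)$ and $\sum_{x\in B}\hat q[\nabla\varphi]$ agree on affine functions, so they differ by $O(\mathfrak kL^{-d-1}m^2)$. As $3d/2\ge d+1$, (5.6) gives
$$|g_B(\varphi)-\operatorname{Loc}_B(\varphi)|\lesssim\mathfrak kL^{-d-1}m^3e^{CL^{-2}m^2}.$$
Sum over the $L^d$ blocks of $B'$ and use the lower bound in Lemma 4.3(a). We can fix $L$ so large that
$$\sum_{B\subset B'}|g_B(\varphi)-\operatorname{Loc}_B(\varphi)|\le\tfrac1{32}A^{-1}\|K\|_k\,e^{\frac12W_{k+1}^{(B')^+}(\psi)}. \tag{5.8}$$

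**Step 4.** The new activity. Put
$$h_B:=\tfrac12\sum_{x\in B}\big(q'[\nabla\varphi+\nabla\zeta]-q'[\nabla\varphi]-\mathbb E^qq'[\nabla\zeta]\big)-\operatorname{Loc}_B(\varphi),$$
$$K'(X',\varphi):=\sum_{\pi(X)\cup\bar Y=X'}\mathbb E^q\Big[K(X,\varphi+\zeta)\prod_{B\in Y}(e^{h_B}-1)\Big], \tag{5.9}$$
where $X$ and $Y$ are arbitrary sets of $k$-blocks. Then $\Xi[K']=\mathbb E^q\big[e^{\sum_Bh_B}\,\Xi[K](\cdot+\zeta)\big]$, and (5.2) follows from (5.7).

The pairs $(X,Y)$ in (5.9) split freely over the components of $X'$. The corresponding integrands depend on sets of sites at distance greater than $R_{k+1}/8$. Thus $K'$ factorizes, and it is local and covariant.

We next bound $K'$ when $\mathfrak e\le2\varepsilon_12^{-k}$. For $\varphi=\psi+f$ with $f\in\mathcal B_{k+1}$,
$$|h_B|\le C_L\mathfrak e\big(1+\mathcal D^B(\psi+\zeta)+\mathcal D^B(\psi)+\mathcal N_{k+1}^B(\psi)\big).$$
If $\varepsilon_1$ is small in terms of $L$ and $A$, then (5.1) with $t=A^{-2}$ gives
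$$|e^{h_B}-1|\le3A^{-2}\exp\tfrac\delta2\Big(2^{-k-1}\big(\mathcal D^B(\psi+\zeta)+\mathcal D^B(\psi)\big)+\mathcal N^B_{k+1}(\psi)\Big).$$
Each component $X_i$ of $X$ contributes its weight times $\|K\|_kA^{-|X_i|}\le A^{-2|\pi(X_i)|}$. This follows from (5.4) for large sets, and from $\|K\|_k\le A^{-1}$ for small ones.

By Lemma 4.3(a),(b), the product of the weights of the components is at most $\exp\frac12W_k^{(X')^+}(\psi+\zeta)$. There are at most $C_L^{|X'|}$ pairs $(X,Y)$. Lemmas 4.2 and 4.3 and the recursion (4.6) now give
$$|K'(X',\psi+f)|\le(C_LA^{-2})^{|X'|}\,e^{\frac12W_{k+1}^{(X')^+}(\psi)}. \tag{5.10}$$
Hence $\|K'\|_{k+1}\le1$ if $A\ge C_L$. The same domination gives holomorphy. Together with Lemma 4.2 and Cauchy's formula for $g',g''$, it also gives the stated continuity.

**Step 5.** Show (5.3). Replace $(q',K)$ by $(tq',tK)$, where $K$ is multiplied by $t$ on connected sets. By Step 4, $K'$ is then holomorphic in $|t|<2\varepsilon_12^{-k}/\mathfrak e$, has norm at most $1$, and vanishes at $t=0$ on nonempty sets. By Cauchy's estimate, at $t=1$ it differs from its linear part by at most $4^k\mathfrak e^2/\varepsilon_1^2$ in norm.

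Since $\mathbb E^qh_B=-\operatorname{Loc}_B$, the linear part is
$$\mathbf 1_{|X'|=1}\sum_{B\subset X'}(g_B-\operatorname{Loc}_B)+\sum_{X\text{ large},\ \bar X=X'}\mathbb E^qK(X,\cdot+\zeta).$$
The first term has norm at most $\frac1{32}\|K\|_k$ by (5.8). By (5.4) and the argument for (5.10), the second has norm at most $C_LA^{-1}\|K\|_k$. We fix $A\ge32C_L$, and (5.3) follows. ∎

### 5.3. Bootstrap arguments

**Proof of Theorem 1.3.** Let $\varepsilon_2>0$ be small in terms of the constants of Proposition 5.2. By Proposition 5.1, we can fix $\ell$ such that $\|K_0\|_0\le\varepsilon_2$ whenever $\|F\|_*\le\varepsilon:=\ell^{-C_1-d-4}$. Put $n_0:=4R_0$. Note that $K_0$ does not depend on $q$.

**Step 1.** Choice of the complex covariance. Consider the compact convex set of sequences $(q_0,\dots,q_{N-1})$ of complex symmetric matrices with
$$|q_k|\le2C_2\varepsilon_28^{-k}.$$
Given such a sequence, apply Proposition 5.2 successively with $q=q_0$, $q'=q_k$ and $K=K_k$. Call the results $K_{k+1}$ and $\hat q_k$. By (5.3) and induction,
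$$\|K_k\|_k\le\varepsilon_28^{-k}\qquad(0\le k\le N).$$
Thus $(q_k)_k\mapsto\big(-\sum_{j=k}^{N-1}\hat q_j\big)_k$ maps the set continuously into itself. Brouwer's theorem provides a fixed point. With $q_N:=0$, it satisfies $q_{k+1}=q_k+\hat q_k$ for all $k<N$.

**Step 2.** Conclusion. Write $\propto$ for equality up to a nonzero factor. All integrands below are invariant under adding constants, so zero modes play no role. By (2.3), (4.1) and Proposition 5.1,
$$\Big\langle e^{-\sum_xF_x}\Big\rangle_{n,1,0}\propto\int\Xi[K_0]\,d(\mu_1*\dots*\mu_{N+1})\propto\int e^{\frac12\psi\cdot\mathcal L_q\psi}\,\Xi[K_0](\psi)\,d(\mu_1^q*\dots*\mu_{N+1}^q).$$
Repeated use of Lemmas 4.2 and 4.3(d) shows that the corresponding multiple integral converges absolutely. Applying (5.2) $N$ times, we get
$$\Big\langle e^{-\sum_xF_x}\Big\rangle_{n,1,0}\propto\int\Xi[K_N]\,d\mu_{N+1}^q.$$
There are only $4^d$ blocks of level $N$. By Lemmas 4.2 and 4.3, the last integral differs from $1$ by at most $C_L\varepsilon_2<1$. This proves (1.4). ∎

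**Proof of Theorem 1.1 and Corollary 1.4.** Fix $\beta_0>0$ and $u_0\in\mathbb R^d$, and apply Theorem 1.3 to the potential $\beta_0V(u_0+\cdot)$. Let $w=(\beta,u,z)$ range over a small complex polydisc around $w_0=(\beta_0,u_0,0)$. We freeze $u=u_0$ unless (1.3) holds. The local function
$$F^w(\eta):=\beta V(u+\eta(0))-\beta_0V(u_0+\eta(0))+zf(\eta)$$
is holomorphic in $w$, and $\|F^w\|_*=O(|w-w_0|)$. By Theorem 1.3, the functions
$$\mathfrak p_n(w):=n^{-d}\log\Big\langle e^{-\sum_xF^w_x(\nabla\phi)}\Big\rangle_{n,\beta_0,u_0},\qquad\mathfrak p_n(w_0)=0,\qquad n=n_0L^N,$$
are holomorphic on a polydisc that does not depend on $N$.

The integration by parts used for (2.5) gives $\log\langle e^{t\|\nabla\phi\|^2}\rangle_{n,\beta_0,u_0}=O(tn^d)$ for small $t$. So $\operatorname{Re}\mathfrak p_n$ is bounded above uniformly in $N$. By the Borel–Carathéodory inequality and Montel's theorem, a subsequence converges to a holomorphic function. By Lemma 6.2, this function equals $\sigma(w_0)-\sigma(w)$ at real points near $w_0$. This proves the analyticity statements.

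Finally, the finite-volume free energies are concave in $z$ and converge to a differentiable function. Their derivatives at $z=0$, which are $\langle f_0(\nabla\phi)\rangle_{n,\beta,u}$, therefore converge to $\partial_z\sigma(\beta,u,0)$. ∎

## 6. Appendix

**Lemma 6.1 ([BL, HS, NS, Bo]).** *Let $H\in C^2(\mathbb R^m)$ have bounded Hessian, with $H''\ge\mathsf A$ for a constant positive matrix $\mathsf A$. Let $\nu$ be the probability measure proportional to $e^{-H}$, and let $f,g$ be Lipschitz.*

- *(i) (Prékopa) If $G(x,y)$ is convex, then so is $-\log\int e^{-G(x,y)}dy$, whenever the integral is finite.*
- *(ii) (Brascamp–Lieb) $\operatorname{Var}_\nu f\le\nu[\partial f\cdot\mathsf A^{-1}\partial f]$.*
- *(iii) (Helffer–Sjöstrand) $\operatorname{Cov}_\nu(f,g)=\nu[\partial f\cdot\mathbf u]$, where $\mathbf u\in H^1(\nu;\mathbb R^m)$ solves $(\partial^*\partial+H'')\mathbf u=\partial g$. The operator $\partial^*\partial\ge0$ acts on each component separately.*
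- *(iv) (Gaussian Poincaré inequality) A functional of a Brownian motion that is $c$-Lipschitz under Cameron–Martin shifts has variance at most $c^2$.*

The next fact is well known (see e.g. [FS, Sh]). We include a proof that covers our setting.

**Lemma 6.2.** *Let $F$ be a real $C^2$ local function with bounded Hessian, and suppose that $H(\phi)=\sum_xF_x(\nabla\phi)$ satisfies $H''\ge c\mathcal L_I$. Let $Z_n:=\int e^{-H}\prod_{x\ne0}d\phi(x)$. Then $n^{-d}\log Z_n$ converges.*

*Proof.* Let $m$ be large, $m^2\le n\le m^8$ and $h:=\log^2m$. By translation invariance $\nabla\phi$ has mean zero, and hence so does $\phi$. Since $d\ge2$, Lemma 6.1(ii) applied to the tilted measures gives $\log\langle e^{t\phi(x)}\rangle\le Ct^2\log n$. Thus the event $\max|\phi|\le h$ has probability at least $\frac12$, and on this event each term of $H$ is $O(h^2)$.

Place $\lfloor n/m\rfloor^d-1$ disjoint cubes of side $m$ in $\mathbb T\setminus\{0\}$. Drop the $O(n^d/m)$ terms of $H$ that are not contained in one of these cubes. The integral over $\{\max|\phi|\le h\}$ then factorizes, and we get
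$$n^{-d}\log Z_n=y_m+O(h^2/m),$$
where $y_m$ does not depend on $n$. It follows that $|n^{-d}\log Z_n-(n')^{-d}\log Z_{n'}|\le Cn^{-1/3}$ for $n\le n'\le n^2$. So the sequence is Cauchy. ∎

## References

[ABKM] S. Adams, S. Buchholz, R. Kotecký, S. Müller, Cauchy–Born rule from microscopic models with non-convex potentials, arXiv:1910.13564.

[AKM] S. Adams, R. Kotecký, S. Müller, Strict convexity of the surface tension for non-convex potentials, arXiv:1606.09541.

[AD] S. Armstrong, P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, arXiv:2203.14926.

[AW] S. Armstrong, W. Wu, $C^2$ regularity of the surface tension for the ∇φ interface model, Comm. Pure Appl. Math. 75 (2022).

[Bo] V. Bogachev, *Gaussian Measures*, Amer. Math. Soc., 1998.

[BL] H. Brascamp, E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, J. Funct. Anal. 22 (1976).

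[Br] D. Brydges, Lectures on the renormalisation group, IAS/Park City Math. Ser. 16 (2009).

[BGM] D. Brydges, G. Guadagni, P. Mitter, Finite range decomposition of Gaussian processes, J. Stat. Phys. 115 (2004).

[BY] D. Brydges, H.-T. Yau, Grad φ perturbations of massless Gaussian fields, Comm. Math. Phys. 129 (1990).

[Bu] S. Buchholz, Finite range decomposition for Gaussian measures with improved regularity, J. Funct. Anal. 275 (2018).

[BCS] S. Buchholz, C. Cotar, F. Schweiger, Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field, arXiv:2608.14526.

[CS] J. Conlon, T. Spencer, A strong central limit theorem for a class of random surfaces, Comm. Math. Phys. 325 (2014).

[D] P. Dario, Hydrodynamic limit for a class of degenerate convex ∇φ-interface models, arXiv:2409.20405.

[DS] R. Dobrushin, S. Shlosman, Completely analytical interactions: constructive description, J. Stat. Phys. 46 (1987).

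[FS] T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg–Landau ∇φ interface model, Comm. Math. Phys. 185 (1997).

[GK] K. Gawędzki, A. Kupiainen, Block spin renormalization group for dipole gas and $(\nabla\phi)^4$, Ann. Physics 147 (1983).

[HSV] M. Hairer, A. Stuart, J. Voss, Analysis of SPDEs arising in path sampling II, Ann. Appl. Probab. 17 (2007).

[HS] B. Helffer, J. Sjöstrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).

[I] S. Isakov, Nonanalytic features of the first order phase transition in the Ising model, Comm. Math. Phys. 95 (1984).

[JO] M. Josien, F. Otto, The annealed Calderón–Z|ygmund estimate as convenient tool in quantitative stochastic homogenization, J. Funct. Anal. 283 (2022).

[NS] A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997).

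[OP] E. Olivieri, P. Picco, Cluster expansion for $d$-dimensional lattice systems and finite-volume factorization properties, J. Stat. Phys. 59 (1990).

[Sh] S. Sheffield, *Random Surfaces*, Astérisque 304 (2005).

[WX] L. Wang, Q. Xu, Annealed Calderón–Zygmund estimates for elliptic operators with random coefficients on $C^1$ domains, arXiv:2405.19102.
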